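\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Hol}{\mathcal O}
\newcommand{\vare}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bp}{{\sc Proof: }}
\newcommand{\ep}{{}\hfill $\Box$ \vskip 5pt \par}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Convex Sets with Oka Complements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the closed convex subsets of $\C^n$ whose complements are
Oka manifolds: they are the ones that contain at most one complex
affine hyperplane. The same method shows that removing a compact
holomorphically convex set from a Stein manifold of dimension at least
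two with the volume density property leaves an Oka manifold. As
applications, for every $n\ge 2$ the complements in $\C^n$ of $\R^n$,
of the closed tube over a pointed convex cone, and of any closed subset
of the torus $\T^n$ are Oka.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

We write $\D$ for the open unit disk, $\T$ for its boundary, and $B_r$
for the open ball of radius $r$ about the origin of $\C^n$. If $A$ is a
compact subset of $\C^N$ and $Y$ is a complex manifold, then $\Hol(A,Y)$
will denote the set of maps into $Y$ that are holomorphic on some
neighborhood of $A$.

The manifold $Y$ is called {\em Oka} if, for every $N$ and every compact
convex $A\subset\C^N$, each map in $\Hol(A,Y)$ is a uniform limit on $A$
of entire maps $\C^N\to Y$. F.~Forstneri\v c showed that this Runge
property is equivalent to the Oka principle with approximation for maps
from all Stein manifolds to $Y$ \cite{for06,for17}.

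Let $E$ be a closed convex set in $\C^2$, and consider its complement.
If $E$ is a complex line, the complement is a complex Lie group, and
is Oka. If $E=[0,1]\times\C$, then by Picard's theorem every entire map
that avoids $E$ has constant first coordinate, and the complement is
not Oka. For $E=\R^2$, the question is whether two holomorphic functions
that are never real at the same point can be approximated by two entire
functions with the same property.

Y.~Kusakabe proved that for $n\ge2$ the complement of a compact
polynomially convex set in $\C^n$ is Oka \cite{kus24}. He also treated
certain unbounded sets, and showed that $\C^n\setminus\R^k$ is Oka
unless $(n,k)$ is $(2,1)$, $(2,2)$ or $(3,3)$; these three cases were
left undecided. Forstneri\v c and E.F.~Wold \cite{fw24} settled the
first of them, and proved that $\C^n\setminus E$ is Oka whenever the
closed convex set $E$ contains no real affine line. Their results leave
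open which convex sets that do contain lines have Oka complements,
$\R^2\subset\C^2$ being the basic example.

We answer this in Theorem~\ref{thmb}. The obstruction that comes from
Picard's theorem turns out to be the only one: the complement of a
closed convex set $E\ne\C^n$ is Oka if and only if $E$ does not contain
two different complex affine hyperplanes.

A second question concerns the ambient manifold. Kusakabe's theorem on
compact sets holds in every Stein manifold with the density property.
Both his proof and the later one in \cite{fw20} use basins of
attraction, so they do not apply when one has only volume preserving
automorphisms to work with. We show in Theorem~\ref{thmc} that the
conclusion also holds for Stein manifolds with the volume density
property, such as $(\C^*)^n$. It follows that the theorem is true in
every affine homogeneous space of dimension at least two
(Corollary~\ref{cord2}), and that the complement in $\C^n$ of any closed
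subset of $\T^n$ is Oka (Corollary~\ref{cord3}). The papers just cited
are the closest work we know of. We claim no priority for individual
examples, such as $\R^n$, that may have been treated in recent
preprints.

The idea of the proofs is simple. If an automorphism nearly fixes every
point of $E$, then it sends points that are well away from $E$ to points
outside $E$, however wildly it moves them. So a map $f$ that avoids $E$
can be altered by applying to $f(x)$ such an automorphism, depending
holomorphically on $x$. We need to control the result only for $x$ in
two disjoint convex sets, and there it is enough for the automorphism to
be close to a translation near $f(x)$. When $E$ is convex, we build the
automorphisms from shears whose coefficients are exponentials that are
bounded on $E$.

The paper is arranged in four sections. Section~\ref{seca} reduces the
Oka property to a statement about small deformations.
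Section~\ref{secb} verifies that statement for complements of convex
sets, and Section~\ref{secc} does so in manifolds with the volume
density property. Section~\ref{secd} contains the applications.

\section{A Criterion for the Oka Property}
\label{seca}

In this section $Y$ is a complex manifold of dimension $n$, with a
complete distance function $d$ that induces its topology.

\begin{definition}
\label{defa}
{\rm
Let $A\subset\C^N$ be compact and convex, and let $f\in\Hol(A,Y)$.
A {\em thickening} of $f$ is a holomorphic map
$\sigma:U\times B_r\to Y$, where $U$ is an open set containing $A$, such
that $\sigma(x,0)=f(x)$ and $\sigma(x,\cdot)$ is injective for each $x$.

We shall call the thickening {\em mobile} if the following holds.
Whenever $K$ and $C$ are disjoint compact convex subsets of $A$,
$v\in\Hol(K,B_{r/4})$, and $\vare>0$, there is a map
$\tau\in\Hol(A\times\overline B_{r/4},Y)$ such that, for $|w|\le r/4$,
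\begin{align}
d\bigl(\tau(x,w),\ \sigma(x,w+v(x))\bigr)&<\vare &&(x\in K),
\label{eqa1}\\
d\bigl(\tau(x,w),\ \sigma(x,w)\bigr)&<\vare &&(x\in C).
\label{eqa2}
\end{align}
}
\end{definition}

Note that $(x,w)\mapsto(x,\sigma(x,w))$ is an injective holomorphic map
between manifolds of the same dimension. So it is biholomorphic onto a
neighborhood of the graph of $f$, and we can use $w$ as a fiber
coordinate there.

\begin{theorem}
\label{thma}
Suppose that for every $N$ and every compact convex $A\subset\C^N$, each
$f\in\Hol(A,Y)$ has a mobile thickening. Then $Y$ is Oka.
\end{theorem}

The plan of the proof, which is to pass from one map to another between
two disjoint convex sets and then to glue, comes from Kusakabe's
characterizations of Oka manifolds \cite{kus17,kus21}. We need a simple
case of the splitting lemma of M.~Gromov and Forstneri\v c; see
\cite{gro89} and \cite[Section 5.9]{for17}. All norms in the lemma are
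supremum norms.

\begin{lemma}
\label{lema}
Let $D\subset\C^N$ be a bounded, smoothly bounded, strongly convex
domain, let $\ell$ be a real affine function, and let $s<t$. Set
$$
D^-=D\cap\{\ell<t\},\qquad D^+=D\cap\{\ell>s\},\qquad D^0=D^-\cap D^+ .
$$
There is a constant $M\ge1$ with the following property. If
$c:D^0\times B_\rho\to\C^n$ is holomorphic and $\|c\|\le\rho/4M$, then
there are holomorphic maps $a:D^-\to\C^n$ and $b:D^+\to\C^n$, of norm at
most $M\|c\|$, such that
$$
b(x)=a(x)+c(x,a(x))\qquad(x\in D^0).
$$
\end{lemma}
\bp
Let $\chi$ be a smooth function of $\ell$ that equals $1$ near
$\{\ell\le s\}$ and $0$ near $\{\ell\ge t\}$. There is a linear solution
operator $J$ for $\bar\partial$ on $D$ that is bounded in the supremum
norm \cite[Chapter 2]{hl84}. If $h:D^0\to\C^n$ is bounded and
holomorphic, then $h\,\bar\partial\chi$ extends by zero to a bounded
$\bar\partial$-closed form on $D$. Put
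$$
L^-h=(\chi-1)h-J(h\,\bar\partial\chi),\qquad
L^+h=\chi h-J(h\,\bar\partial\chi).
$$
Then $L^\pm h$ is holomorphic on $D^\pm$, and $L^+h-L^-h=h$ on $D^0$.
Let $M\ge1$ bound the norms of $L^\pm$.

If $\|h\|\le\|c\|$, then $\|L^-h\|\le\rho/4$. By Cauchy's estimate, the
derivative of $c(x,\cdot)$ on $\overline B_{\rho/4}$ has norm at most
$1/3M$. Therefore $h\mapsto c(\cdot,L^-h)$ is a contraction of the ball
$\{\|h\|\le\|c\|\}$. Let $h$ be its fixed point, and take $a=L^-h$ and
$b=L^+h$.
\ep

{\sc Proof of Theorem~\ref{thma}:}
Let $L\subset\C^N$ be compact and convex, let $\ell$ be a real affine
function, and suppose that $L_0=L\cap\{\ell\le0\}$ is not empty. It is
enough to prove that
\begin{equation}
\label{eqa3}
\mbox{each $f\in\Hol(L_0,Y)$ is a uniform limit on $L_0$ of maps in
$\Hol(L,Y)$.}
\end{equation}
Indeed, a map that is holomorphic near a compact convex set is
holomorphic near some convex polytope containing that set. The polytope
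is cut out of any larger cube by finitely many half-spaces. Discarding
them one at a time, we can use (\ref{eqa3}) to approximate the given map
by one that is holomorphic near the cube. Repeating this along an
exhaustion of $\C^N$ by cubes, with summable errors, yields an entire
map.

To prove (\ref{eqa3}), choose a bounded, smoothly bounded, strongly
convex domain $D_0\supset L$ and a number $t_0>0$ so that $f$ is
holomorphic near
$$
A=\overline D_0\cap\{\ell\le t_0\}.
$$
Fix $x_0\in L_0$. The maps $x\mapsto f(x_0+\theta(x-x_0))$, for
$0\le\theta\le1$, form a path in $\Hol(A,Y)$ from a constant to $f$, and
each has a mobile thickening. By compactness of $[0,1]$, we can select
maps $f_0,\dots,f_m$ from this path, with $f_0$ constant and $f_m=f$, so
that for each $j<m$ one of these thickenings
$\sigma:U\times B_r\to Y$ satisfies
\begin{equation}
\label{eqa4}
f_j(x),\ f_{j+1}(x)\ \in\ \sigma(x,B_{r/10})\qquad(x\in A).
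\end{equation}
Now choose numbers $t_0>t_1>\dots>t_m>0$, and smoothly bounded strongly
convex domains $D_0\Supset D_1\Supset\dots\Supset D_m\supset L$. Let
$A_j=\overline D_j\cap\{\ell\le t_j\}$. We shall show by induction that
$f_j$ is a uniform limit on $A_j$ of maps in $\Hol(\overline D_j,Y)$.
This is trivial for $j=0$, and for $j=m$ it implies (\ref{eqa3}).

Assume that it holds for some $j<m$, and let $\sigma$ be as in
(\ref{eqa4}). Fix $g\in\Hol(\overline D_j,Y)$ so close to $f_j$ that
$g(x)\in\sigma(x,B_{r/10})$ for $x\in A_j$. Let $\sigma'$ be a thickening
of $g$. For $\rho$ small enough, $\sigma'(x,w)$ is defined for
$|w|<2\rho$, and
$$
\sigma'(x,w)=\sigma(x,u(x,w)),\qquad |u(x,w)|<r/8,
$$
for $(x,w)$ near $A_j\times\overline B_\rho$, where $u$ is holomorphic.
Write $f_{j+1}(x)=\sigma(x,u_1(x))$ and let $v(x)=u_1(x)-u(x,0)$. Then
$|v|<r/5$ on $A_j$.

Fix $s$ with $t_{j+1}<s<t_j$. Apply Definition~\ref{defa} to $\sigma$,
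with $K=A_{j+1}$ and $C=A_j\cap\{\ell\ge s\}$, to get a map $\tau$
depending on $\vare$. By (\ref{eqa2}), as $\vare\to0$ the maps
$\tau(x,u(x,w))$ converge to $\sigma'(x,w)$ uniformly on
$C\times\overline B_\rho$. So for small $\vare$ we can write
$$
\tau(x,u(x,w))=\sigma'(x,w+c(x,w))\qquad(x\in C,\ |w|\le\rho),
$$
where $c$ is holomorphic and $\|c\|\to0$ as $\vare\to0$. Let $a$ and $b$
be given by Lemma~\ref{lema}, with $D=D_j$ and $t=t_j$. Define
$$
G(x)=
\begin{cases}
\tau\bigl(x,u(x,a(x))\bigr), & x\in D^-,\\
\sigma'(x,b(x)), & x\in D^+ .
\end{cases}
$$
The two formulas agree on $D^0$, so $G$ maps $D_j$ holomorphically into
$Y$. In particular $G\in\Hol(\overline D_{j+1},Y)$.

Finally, $A_{j+1}\subset D^-$. By (\ref{eqa1}), on $A_{j+1}$ the map $G$
is within $\vare$ of $\sigma(x,u(x,a(x))+v(x))$. Since $\|a\|\to0$ as
$\vare\to0$, this converges uniformly to $\sigma(x,u_1(x))=f_{j+1}(x)$,
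which completes the induction.
\ep

\section{Complements of Convex Sets in $\C^n$}
\label{secb}

For a non-empty closed convex set $E\subset\C^n$, let $\Lambda(E)$ be
the set of complex linear functionals whose real parts are bounded above
on $E$. By the Hahn--Banach theorem, $E$ is an intersection of
half-spaces $\{\re\lambda\le c\}$ with $\lambda\in\Lambda(E)$. We write
$E_\eta$ for the set of points whose distance from $E$ is at most
$\eta$.

If $\mu$ is a complex linear functional and $\mu(b)=0$, then the vector
field $e^{\mu(z)}b$ is complete. Its flow consists of the shears
\begin{equation}
\label{eqb1}
z\ \mapsto\ z+t\,e^{\mu(z)}b .
\end{equation}
When $\mu\in\Lambda(E)$ and $t$ is small, these move all the points of
$E$ by a uniformly small amount. For example, if $E=\R^n$, then
$\Lambda(E)$ consists of the functionals $z\mapsto i\,\xi\cdot z$ with
$\xi\in\R^n$.

\begin{theorem}
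\label{thmb}
Let $E$ be a closed convex proper subset of $\C^n$. Then
$\C^n\setminus E$ is Oka if and only if $E$ contains at most one complex
affine hyperplane.
\end{theorem}

We shall need the following approximation lemma, which we state in
enough generality to be used again in Section~\ref{secc}. It is a
routine consequence of Cartan's theorems and the Oka--Weil theorem, for
which see \cite{hor90}; the same separation of a graph from a product
set is used in \cite{fw20}.

\begin{lemma}
\label{lemb}
Let $Z$ be a Stein manifold and $S$ a compact $\Hol(Z)$-convex subset.
Let $A\subset\C^N$ be compact and convex, let
$F\in\Hol(A,Z\setminus S)$, and let $\Omega\subset\C^N\times Z$ be an
open set containing $\Gamma=\{(x,F(x)):x\in A\}$. Then $\Gamma$ has a
compact neighborhood $T\subset\Omega$, disjoint from $A\times S$, with
the following property. If $\beta$ is a holomorphic section over $\Omega$
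of the pull-back of a holomorphic vector bundle on $Z$, then there are
holomorphic sections over $\C^N\times Z$, polynomial in $x$, that
converge uniformly to $\beta$ on $T$ and to $0$ on $A\times S$.
\end{lemma}
\bp
Let $U$ be an open convex neighborhood of $A$ on which $F$ is
holomorphic. The graph of $F$ over $U$ is a closed submanifold of the
Stein manifold $U\times Z$, and it misses the compact holomorphically
convex set $A\times S$. So there are $h_1,\dots,h_k\in\Hol(U\times Z)$
that vanish on the graph and have no common zero on $A\times S$. Solve
$\sum a_ih_i=1$ on a Stein neighborhood of $A\times S$, and approximate
each $a_i$ on $A\times S$ by some $a_i'\in\Hol(U\times Z)$. Then
$\chi=1-\sum a_i'h_i$ equals $1$ on $\Gamma$, and we can arrange that
$|\chi|<1/3$ on $A\times S$.

The set $\Gamma$ is holomorphically convex in $U\times Z$. It therefore
has a compact holomorphically convex neighborhood $T\subset\Omega$ on
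which $|\chi-1|<1/3$.

Given $\beta$, first approximate it on $T$ by a section $\beta'$ over
$U\times Z$. By Runge's theorem, there are polynomials $p$ in one
variable that converge to $0$ on $\{|\zeta|\le1/3\}$ and to $1$ on
$\{|\zeta-1|\le1/3\}$. The sections $p(\chi)\beta'$ converge to $\beta'$
on $T$ and to $0$ on $A\times S$. As $U\times Z$ is Runge in
$\C^N\times Z$, they can be approximated by sections over
$\C^N\times Z$, and these in turn by their Taylor polynomials in $x$.
\ep

{\sc Proof of Theorem~\ref{thmb}:}
We can assume that $E$ is not empty. As $E\ne\C^n$, the set $\Lambda(E)$
contains a non-zero functional $\lambda$. This functional is constant on
every complex hyperplane that lies in $E$.

(Necessity) If $E$ contains two complex hyperplanes, they are level sets
of $\lambda$. By Picard's theorem, $\lambda\circ g$ is constant for every
entire map $g:\C\to\C^n\setminus E$. So a small analytic disk in
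$\C^n\setminus E$ on which $\lambda$ is not constant cannot be
approximated by such maps.

(Sufficiency) Let $k$ be the dimension of the complex span of
$\Lambda(E)$. In suitable coordinates $E=E'\times\C^{n-k}$, where
$E'\subset\C^k$ is closed and convex and $\Lambda(E')$ spans the dual of
$\C^k$. If $k=1$, the hypothesis forces $E'$ to be a point, and
$\C^*\times\C^{n-1}$ is Oka. A product of Oka manifolds is Oka, so we may
assume from now on that $k=n\ge2$.

Let $Y=\C^n\setminus E$, let $A\subset\C^N$ be compact and convex, and
let $f\in\Hol(A,Y)$. By Theorem~\ref{thma}, it suffices to show that
$\sigma(x,w)=f(x)+w$ is mobile when its radius $r$ is small. The points
$\sigma(x,\cdot)$ in (\ref{eqa1}) and (\ref{eqa2}) lie in a fixed compact
subset of $Y$, so we may use the Euclidean distance there.

Each point of the compact set $f(A)$ can be strictly separated from $E$.
So there are $\lambda_1,\dots,\lambda_M\in\Lambda(E)$ and numbers
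$c_j>\sup_E\re\lambda_j$ such that the polyhedron
$$
P=\{z:\ \re\lambda_j(z)\le c_j,\ 1\le j\le M\}
$$
misses $f(A)$. Enlarging the list, we can assume that
$\lambda_1,\dots,\lambda_n$ are linearly independent over $\C$. Fix
$\eta>0$ with $E_{2\eta}\subset P$. Define $e:\C^n\to\C^M$ by
$$
e(z)=\bigl(e^{\lambda_1(z)-c_1},\dots,e^{\lambda_M(z)-c_M}\bigr).
$$
Then $P=e^{-1}(\overline\D^M)$, and $F=e\circ f$ avoids $\overline\D^M$.

On a neighborhood $\Omega$ of the graph of $F$, define a holomorphic map
$W$ with values in $\C^n$ by the equations
$$
\lambda_j(W(x,\zeta))=\log\frac{\zeta_j}{F_j(x)},\qquad 1\le j\le n,
$$
using the principal branch of the logarithm. Let $T$ be given by
Lemma~\ref{lemb}, with $Z=\C^M$ and $S=\overline\D^M$. Choose $r>0$ so
small that
\begin{equation}
\label{eqb2}
\bigl(x,e(f(x)+w)\bigr)\in T
\quad\mbox{and}\quad
W\bigl(x,e(f(x)+w)\bigr)=w
\end{equation}
whenever $x\in A$ and $|w|\le r$. Because $T$ misses
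$A\times\overline\D^M$, we have
\begin{equation}
\label{eqb3}
f(x)+w\notin P\qquad(x\in A,\ |w|\le r).
\end{equation}
In particular, $\sigma$ is a thickening of $f$ of radius $r$.

Now let $K$, $C$, $v$ and $\vare$ be as in Definition~\ref{defa}, with
$\vare<r/16$. The union of two disjoint compact convex sets is
polynomially convex, so there is a polynomial map $q:\C^N\to\C^n$ with
\begin{equation}
\label{eqb4}
|q-v|<\vare\ \mbox{ on }K,\qquad |q|<\vare\ \mbox{ on }C .
\end{equation}
We keep $q$ fixed; it may be very large on the rest of $A$.

By Lemma~\ref{lemb}, there is a sequence of polynomial maps
$H(x,\zeta)$ converging to $W$ on $T$ and to $0$ on
$A\times\overline\D^M$. For each of them put $h(x,z)=H(x,e(z))$. By
(\ref{eqb2}), uniformly for $x\in A$, the maps $h$ converge to $z-f(x)$
on $\{|z-f(x)|\le r\}$ and to $0$ on $P$. Define a vector field $V$ by
$$
V_i(x,z)=\frac1{n-1}\sum_{l=1}^n\frac{\partial}{\partial z_l}
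\bigl(q_i(x)h_l(x,z)-q_l(x)h_i(x,z)\bigr).
$$
If $h$ is replaced by $z-f(x)$, this formula gives $q_i(x)$. So, by
Cauchy's estimates, we can fix $H$ such that for all $x\in A$
\begin{align}
|V(x,z)-q(x)|&\le\vare&&\mbox{if }\ |z-f(x)|\le 3r/4,\label{eqb5}\\
|V(x,z)|&\le\eta/2&&\mbox{if }\ z\in E_\eta.\label{eqb6}
\end{align}

The map $h$ is a finite sum $\sum_\mu e^{\mu(z)}a_\mu(x)$, where each
$a_\mu$ is a polynomial map and each $\mu$ is a combination of the
$\lambda_j$ with non-negative integer coefficients. Therefore
$$
V(x,z)=\sum_\mu e^{\mu(z)}b_\mu(x),
\qquad
b_\mu=\frac{\mu(a_\mu)\,q-\mu(q)\,a_\mu}{n-1}.
$$
Notice that $\mu(b_\mu)=0$. So each term generates a flow of the form
(\ref{eqb1}). Let $\Theta_{x,t}$ be the composition, in some fixed order,
of the time $t$ maps of these flows. It is an automorphism of $\C^n$ that
depends holomorphically on $x$.

The finitely many terms $e^{\mu(z)}b_\mu(x)$, and their derivatives in
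$z$, are bounded when $x\in A$ and $z$ is within distance $1$ of the set
$Q=P\cup(f(A)+\overline B_r)$. Hence, as $t\to0$,
\begin{equation}
\label{eqb7}
\Theta_{x,t}^{\pm1}(z)=z\pm tV(x,z)+O(t^2)
\end{equation}
uniformly on $A\times Q$, although $Q$ need not be compact. For a large
integer $m$, let $\Phi_x$ be the $m$-th iterate of $\Theta_{x,1/m}$, and
define
$$
\tau(x,w)=\Phi_x(f(x)+w).
$$

By (\ref{eqb6}) and (\ref{eqb7}), if $m$ is large then
$\Theta_{x,1/m}^{-1}$ moves each point of $E_\eta$ by at most $\eta/m$.
Applying it $m$ times, we get
$$
\Phi_x^{-1}(E)\ \subset\ E_\eta\ \subset\ P\qquad(x\in A).
$$
Together with (\ref{eqb3}), this shows that $\tau$ maps
$A\times\overline B_{r/4}$, and therefore a neighborhood of it, into $Y$.

By (\ref{eqb5}) and (\ref{eqb7}), if $m$ is large then also
$$
\Bigl|\Theta_{x,1/m}(z)-z-\frac{q(x)}m\Bigr|\le\frac{2\vare}m
\qquad(x\in A,\ |z-f(x)|\le3r/4).
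$$
Let $x\in K\cup C$ and $|w|\le r/4$. Then $|w|+|q(x)|+2\vare<3r/4$, so
this estimate applies at each of the $m$ steps of the orbit of $f(x)+w$.
Thus
$$
|\tau(x,w)-f(x)-w-q(x)|\le2\vare .
$$
By (\ref{eqb4}), we obtain (\ref{eqa1}) and (\ref{eqa2}) with $3\vare$ in
place of $\vare$. So $\sigma$ is mobile.
\ep

\section{The Volume Density Property}
\label{secc}

A complex manifold has the {\em density property} if the Lie algebra
generated by its complete holomorphic vector fields is dense, for
locally uniform convergence, in the space of all holomorphic vector
fields. Now let $\omega$ be a nowhere vanishing holomorphic form of top
degree, and call a field $V$ {\em divergence free} if the contraction
$\iota_V\omega$ is closed. The manifold has the {\em volume density
property} with respect to $\omega$ if the complete divergence free fields
generate a dense Lie subalgebra of the divergence free fields. These
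notions are due to D.~Varolin \cite{var01}, following work of
E.~Anders\'en and L.~Lempert on $\C^n$ \cite{and90,al92}.

Kusakabe's theorem on compact sets is the following \cite{kus24}.

\begin{theorem}
\label{thmk}
{\rm [Kusakabe]} If $X$ is a Stein manifold with the density property
and $S\subset X$ is compact and $\Hol(X)$-convex, then $X\setminus S$ is
Oka.
\end{theorem}

We prove its volume preserving counterpart.

\begin{theorem}
\label{thmc}
Let $X$ be a Stein manifold of dimension $n\ge2$ with the volume density
property. If $S\subset X$ is compact and $\Hol(X)$-convex, then
$X\setminus S$ is Oka.
\end{theorem}

In place of the explicit shears, we shall use a standard fact from
Anders\'en--Lempert theory. See \cite[Section 4.8]{for17} for a proof.

\begin{theorem}
\label{thmal}
Let $V$ belong to the Lie algebra generated by finitely many complete
holomorphic vector fields on a complex manifold. Suppose that the flow
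of $V$ exists for $0\le t\le1$ at each point of a compact set. Then, on
that set, its time one map is a uniform limit of compositions of flows of
the given complete fields.
\end{theorem}

{\sc Proof of Theorem~\ref{thmc}:}
Let $A\subset\C^N$ be compact and convex, and let
$f\in\Hol(A,X\setminus S)$. By Theorem~\ref{thma}, we need only find a
mobile thickening of $f$. Choose a compact $\Hol(X)$-convex neighborhood
$S'$ of $S$ that misses $f(A)$.

Over a convex neighborhood $U$ of $A$, the bundle $f^*TX$ is
holomorphically trivial. By Cartan's Theorem B, a frame for it extends
to $n$ holomorphic vector fields on $U\times X$ that are tangent to the
fibers $\{x\}\times X$. Composing their local flows and shrinking $U$, we
get a thickening $\sigma$ of $f$. Write
$\sigma(x,\cdot)^*\omega=\kappa(x,w)\,dw_1\wedge\dots\wedge dw_n$. After
replacing the coordinate $w_1$ by $\int_0^{w_1}\kappa\,dw_1$ and shrinking
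again, we can assume that $\kappa=1$.

Let $\Omega$ be the image of $(x,w)\mapsto(x,\sigma(x,w))$. Let $T$ be
given by Lemma~\ref{lemb}, applied to $X$, $S'$ and $f$. Restrict
$\sigma$ to a radius $r$ so small that $(x,\sigma(x,w))\in T$ for $x\in A$
and $|w|\le r$. In particular,
\begin{equation}
\label{eqc1}
\sigma(x,w)\notin S'\qquad(x\in A,\ |w|\le r).
\end{equation}

Let $K$, $C$, $v$ and $\vare<r/50$ be given, and choose a polynomial map
$q$ satisfying (\ref{eqb4}). On $\Omega$, regard $q$ as the vector field
$\sum q_i(x)\,\partial/\partial w_i$, and let
$R=\sum w_i\,\partial/\partial w_i$. Then
$$
\beta=\frac1{n-1}\,\iota_R\,\iota_q\,\omega
$$
is an $(n-2)$-form along the fibers. By Cartan's formula, its exterior
derivative along the fibers is $\iota_q\omega$.

By Lemma~\ref{lemb}, there are holomorphic $(n-2)$-forms $\beta'$ on $X$,
depending polynomially on $x$, that converge to $\beta$ on $T$ and to $0$
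on $A\times S'$. Define $V$ by $\iota_V\omega=d\beta'$, where $d$ acts on
$X$. Then $V$ is a finite sum $\sum x^\alpha V_\alpha$, with each
$V_\alpha$ a divergence free field on $X$. By Cauchy's estimates, we can
choose $\beta'$ so that for all $x\in A$:

\smallskip
\noindent
(i) in the coordinate $w$, we have $|V-q|<\vare$ for $|w|\le 9r/10$;

\noindent
(ii) the flow of $-V$ from any point of $S$ exists for $0\le t\le1$ and
stays in the interior of $S'$.
\smallskip

\noindent
Both conditions persist under small perturbations. So, by the volume
density property, we can assume that each $V_\alpha$ is a Lie combination
of complete fields. A complete field on $X$ multiplied by $x^\alpha$ is
complete on $\C^N\times X$, and $x^\alpha[V',V'']=[x^\alpha V',V'']$ for
fields $V'$, $V''$ on $X$. Therefore $V$ is a Lie combination of complete
fields on $\C^N\times X$ that are tangent to the fibers.

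Apply Theorem~\ref{thmal} to $-V$ on the compact set
$$
(A\times S)\ \cup\ \{(x,\sigma(x,w)):\ x\in K\cup C,\ |w|\le3r/5\}.
$$
The flow from the second set exists up to time one by (i), because
$3r/5+|q|+\vare<9r/10$ on $K\cup C$. We obtain a holomorphic automorphism
$(x,y)\mapsto(x,\Psi_x(y))$ of $\C^N\times X$ such that
$\Psi_x(S)\subset S'$ for $x\in A$, and such that, in the coordinate $w$,
\begin{equation}
\label{eqc2}
|\Psi_x(w)-w+q(x)|<2\vare\qquad(x\in K\cup C,\ |w|\le3r/5).
\end{equation}
Define
$$
\tau(x,w)=\Psi_x^{-1}(\sigma(x,w)).
$$
By (\ref{eqc1}), $\tau$ belongs to
$\Hol(A\times\overline B_{r/4},X\setminus S)$.

Let $x\in K\cup C$ and $|w|\le r/4$. The closed ball of radius $2\vare$
about $w+q(x)$ lies in $B_{3r/5}$. By (\ref{eqc2}), the map
$w'\mapsto w+w'-\Psi_x(w')$ sends this ball into itself, so by Brouwer's
theorem the ball contains a point $w'$ with $\Psi_x(w')=w$. Thus
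$$
\tau(x,w)=\sigma(x,w'),\qquad |w'-w-q(x)|\le2\vare .
$$
As $\sigma$ is uniformly continuous on $A\times\overline B_{3r/5}$ and
$\vare$ is arbitrary, (\ref{eqb4}) shows that $\sigma$ is mobile.
\ep

\section{Applications to Tubes and Tori}
\label{secd}

We begin with two classes of convex sets that contain lines.

\begin{cor}
\label{cord1}
Let $n\ge2$.

\noindent
(i) The complement in $\C^n$ of a real affine subspace of real
codimension at least two is Oka. In particular, $\C^n\setminus\R^n$ is
Oka.

\noindent
(ii) Let $F$ be a closed convex proper subset of $\R^n$. The complement
of the tube $\R^n+iF$ is Oka if and only if $F$ contains no real affine
hyperplane.
\end{cor}
\bp
(i) If such a subspace contains a complex hyperplane, it equals that
hyperplane, by dimension. So Theorem~\ref{thmb} applies.

(ii) The imaginary parts of the points of a complex hyperplane fill
either a real hyperplane or all of $\R^n$. So if $F$ contains no real
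hyperplane, the tube contains no complex one. If $F$ contains
$\{y:\xi\cdot y=c\}$, then the tube contains $\{z:\xi\cdot z=t+ic\}$ for
every real $t$. Now apply Theorem~\ref{thmb}.
\ep

Part (ii) covers the closed tube over any pointed convex cone, for
instance the closure of a product of upper half-planes.

S.~Kaliman and F.~Kutzschebauch proved in \cite{kk17} that a connected
affine homogeneous space of a complex linear algebraic group has the
density property unless it is a line or a torus $(\C^*)^n$. They also
showed that it has the volume density property whenever it carries an
invariant volume form, as the torus does. Combining this with
Theorems~\ref{thmk} and \ref{thmc}, we get:

\begin{cor}
\label{cord2}
Let $X$ be a connected affine homogeneous space of a complex linear
algebraic group, with $\dim X\ge2$. Then the complement of every compact
$\Hol(X)$-convex subset of $X$ is Oka.
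\end{cor}

Our last application concerns compact sets in $\C^n$ that need not be
polynomially convex. It uses the following localization theorem
\cite{kus21}.

\begin{theorem}
\label{thml}
{\rm [Kusakabe]} Suppose that a complex manifold $Y$ is covered by open
sets, each of which is Oka and is the complement of a closed complex
subvariety of $Y$. Then $Y$ is Oka.
\end{theorem}

\begin{cor}
\label{cord3}
If $n\ge2$ and $S$ is a closed subset of $\T^n$, then $\C^n\setminus S$
is Oka.
\end{cor}
\bp
For $a\in\D^n$, let $X_a=\prod_j(\C\setminus\{a_j\})$. This is a copy of
$(\C^*)^n$. By Runge's theorem, $\T$ is holomorphically convex in
$\C\setminus\{a_j\}$, so $\T^n$ is $\Hol(X_a)$-convex. Moreover each
$\overline z_j=1/z_j$ is a uniform limit on $\T^n$ of functions in
$\Hol(X_a)$. By the Stone--Weierstrass theorem, $\Hol(X_a)$ is dense in
$C(\T^n)$, and it follows that $S$ is $\Hol(X_a)$-convex too.

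By Corollary~\ref{cord2}, each $X_a\setminus S$ is Oka. These sets cover
$\C^n\setminus S$, and each is obtained from it by removing $n$
hyperplanes. So Theorem~\ref{thml} applies.
\ep

\end{document}
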